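\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm}
\newcommand{\DEF}[1]{\textsl{#1}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\z}{\mathbf{z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\title[Hitting Kuratowski Subgraphs]{Hitting Kuratowski Subgraphs:
a Constant-Factor Approximation for Weighted Planarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a graph with costs on its vertices, the weighted planarization problem
asks for a cheapest set of vertices whose deletion makes the graph planar. We
give a randomized constant-factor approximation algorithm for this problem,
and hence also for its edge-deletion version. The algorithm rounds a linear
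relaxation in which the covering inequalities for Kuratowski subgraphs are
supplemented by two further families of inequalities.
\end{abstract}

\maketitle

{\small\textsc{Keywords}: Approximation algorithm, planarization, LP rounding,
graph minors.}

%======================================================================
\section{Introduction}

All graphs below are finite, simple and undirected. An instance of the
\DEF{weighted planarization problem} is a graph $G$ with a non-negative
integer cost $c_v$ on each vertex. The task is to find a cheapest vertex set
$X$ such that $G-X$ is planar. Such a set must meet every \DEF{Kuratowski
subgraph}, that is, every subdivision of $K_5$ or $K_{3,3}$, so we call it a
\DEF{hitting set}.

Vertex cover, feedback vertex set and the diamond hitting set problem of
Fiorini, Joret and Pietropaoli~\cite{FJP} are of the same kind: each asks for
a cheapest deletion to a minor-closed class. All three can be approximated
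within a constant factor, and their target classes have bounded treewidth.
Planarization is the basic case in which the treewidth is unbounded. We prove
that it too can be approximated within a constant factor, with arbitrary costs
and no restriction on the degrees (Theorem~\ref{thm:main}).

\subsection{Background and Related Work}

Weighted feedback vertex set has $2$-approximation algorithms~\cite{BBF,BG},
which Chudak, Goemans, Hochbaum and Williamson~\cite{CGHW} explained through
inequalities expressing that forests are sparse. Fiorini et al.~\cite{FJP}
combined covering inequalities for small diamonds with sparsity inequalities
and obtained the factor~$9$. They also showed that the covering inequalities
alone have a logarithmic integrality gap. Kim, Lee and Thilikos~\cite{KLT}
extended the constant-factor result from diamonds to bonds of any fixed size.

For an arbitrary minor-closed class of bounded treewidth, constant factors were
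obtained for unit costs by Fomin et al.~\cite{FLMS} and by Gupta et
al.~\cite{GLLMW}. For general costs, Agrawal et al.~\cite{ALMSZ} obtained a
polylogarithmic factor and W{\l}odarczyk~\cite{W} a constant one.

Much less is known about planarization. The problem is APX-hard~\cite{LY}.
Following work of Chekuri and Sidiropoulos~\cite{CS} on graphs of bounded
degree, Kawarabayashi and Sidiropoulos~\cite{KS} achieved a polylogarithmic
factor in quasi-polynomial time. Jansen and W{\l}odarczyk~\cite{JW} achieved
the factor $O(OPT^{\varepsilon})$ in polynomial time, for every
$\varepsilon>0$. These results concern unit costs, and even for unit costs the
existence of a constant-factor approximation is stated as open
in~\cite{JW,W}. The edge-deletion version is closely tied to the approximation
of crossing numbers~\cite{CMS}.

\subsection{Contribution and Key Ideas}

Our algorithm runs in expected polynomial time and always returns a hitting
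set of cost $O(OPT)$. The constant is very large and we make no attempt to
reduce it. We do not settle the corresponding question for other minor-closed
classes of unbounded treewidth.

We use the round-or-cut method of Carr et al.~\cite{CFLP}. Given a fractional
point, we read its coordinates as vertex lengths, and we either round it or
find a valid inequality that it violates. There are three main ideas.

The first is to put back a constant fraction of a known solution, paying a
constant times the fractional cost. This reduces the problem to graphs of small
diameter. It rests on the sparsity inequalities of~\cite{CGHW,FJP}, applied to
contracted clusters as in~\cite{KLT}. Repeated improvement of a solution also
appears in~\cite{GLLMW}. The labeling procedure of Suurballe and
Tarjan~\cite{ST} then reduces the problem further, to graphs whose diameter
stays small after any one vertex is deleted.

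The second idea is a local-to-global principle for such graphs. If all short
subgraphs are planar, only two things can destroy planarity. One is a
\DEF{corridor}, a long chain of overlapping detours along a short path, which
may carry a M\"obius twist. The other is a \DEF{belt}, which resembles the long
cycle of a bipyramid whose two apices are adjacent. The proof uses Tutte's
theory of bridges~\cite{T}. A precursor in a very special case is the
Kuratowski theorem for tanglegrams~\cite{CSW}.

The third idea concerns the cost of cutting corridors and belts, which can be
nested to unbounded depth. After cutting a corridor we remove the length that
paid for the cut, and we show that no remaining obstruction needs that length.
For belts we introduce a third family of valid inequalities.

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:red}
contains the reductions. Corridors are cut in Section~\ref{sec:corr} and belts
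are defined in Section~\ref{sec:eq}. The local-to-global principle is proved in
Section~\ref{sec:crit}, and belts are cut in Section~\ref{sec:belt}.
Section~\ref{sec:alg} assembles the algorithm.

%======================================================================
\section{Preliminaries}\label{sec:prelim}

We write $c(A)=\sum_{v\in A}c_v$, and similarly for other vectors and for
subgraphs. An inequality is \DEF{valid} if the incidence vector of every
hitting set satisfies it. For every non-planar subgraph $K$, the
\DEF{covering inequality} $x(K)\geqslant1$ is valid.

Until Section~\ref{sec:alg} we fix a non-negative vector $x$. Vertex $v$ has
\DEF{length} $\ell_v=Lx_v$, where $L$ is a large constant chosen after all
other constants. We assume $\ell_v\leqslant1$ for all $v$, and we let
$\vol(A)=\sum_{v\in A}c_v\ell_v$. The length of a subgraph is the sum of the
lengths of its vertices. Distances are measured by giving each edge $uv$ the
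length $(\ell_u+\ell_v)/2$. For a path the two measures differ by at most~$1$.
Any of our procedures may stop and \DEF{reject} $x$, by exhibiting a valid
inequality that $x$ violates. All statements about procedures assume that this
does not happen.

A \DEF{part} is a connected vertex set together with a center and a
shortest-path tree of the subgraph it induces. Its \DEF{radius} is the largest
length of a path from the center in that tree. The \DEF{quotient} of a family
of disjoint parts is the simple graph obtained by contracting each of them and
deleting all other vertices. An edge $e$ of the quotient gives a path $P_e$
between two centers, made of two tree paths and one edge. For every subgraph
$F$ of the quotient, the \DEF{sparsity inequality}
\[
\sum_{e\in E(F)}x(P_e)\geqslant|E(F)|-3|V(F)|
\]
is valid, because the edges whose paths avoid a hitting set form a planar
graph. If the parts have bounded radius and $F$ has minimum degree at least
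$8$, then $x$ violates this inequality. So we may assume that every such
quotient that we build is $7$-degenerate.

We use four published results.
\begin{enumerate}[(F1)]
\item \cite{AGGNT,F} There are constants $\beta,\delta>0$ with the following
property. Given $\Delta>0$ and a planar graph with non-negative edge lengths,
one can sample in polynomial time a partition into clusters that induce
subgraphs of diameter at most $\Delta$, such that any given ball of radius
$\gamma\Delta$ with $\gamma\leqslant\delta$ lies in one cluster with
probability at least $e^{-\beta\gamma}$.
\item \cite{H} A minimum-length cycle basis can be found in polynomial time.
Each of its cycles contains a shortest path between any two of its vertices.
\item \cite{B} Consider distinct bipartitions of a finite set into non-empty
sides, any two of which have a pair of disjoint sides. Then the set can be
mapped to the nodes of a tree whose edges induce these bipartitions
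bijectively.
\item \cite{ML} A graph is planar if its cycle space has a generating family
in which every edge occurs at most twice.
\end{enumerate}

Let $Z$ be an induced cycle, drawn as a strictly convex polygon. Two subsets
of $V(Z)$ \DEF{overlap} if no line has them in opposite closed half-planes. A
\DEF{bridge} of a subgraph $U$ is a component of $U-V(Z)$ together with its
edges to $Z$ in $U$. The ends of these edges on $Z$ are its
\DEF{attachments}, and two bridges overlap if their sets of attachments do. We
say that $U$ is \DEF{tied} (for $Z$) if the overlap graph of its bridges is
connected. The following facts are standard; see~\cite{T}.
\begin{enumerate}[(T1)]
\item If $U$ is tied, all plane embeddings of $Z\cup U$ divide the bridges of
$U$ between the two sides of $Z$ in the same way, up to exchanging the sides.
\item If two families of subsets of $V(Z)$ each have a connected overlap graph
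and their unions overlap, then a member of one overlaps a member of the other.
So the union of two tied subgraphs is tied if their sets of attachments
overlap. It is also tied if they share a vertex outside $Z$.
\item A subdivision of a $3$-connected graph is tied for each of its induced
cycles.
\end{enumerate}

%======================================================================
\section{Reductions}\label{sec:red}

Let $A_0$ be a set of at most one vertex, and let $A$ be disjoint from $A_0$.
To \DEF{solve} $(A,A_0)$ \DEF{with ratio} $\alpha$ is to find $X\subseteq A$
such that $G[(A-X)\cup A_0]$ is planar and $c(X)\leqslant\alpha\,\vol(A)$.

\subsection{Putting vertices back}

\begin{lemma}\label{lem:back}
There is an absolute constant $\Delta$ with the following property. Suppose we
can solve $(A',A_0)$ with ratio $\alpha\geqslant1$ for every $A'\subseteq A$ of
diameter at most $\Delta$ in $G-A_0$. Then we can solve $(A,A_0)$ with ratio
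$O(\alpha)$, using polynomially many calls and expected polynomial time.
\end{lemma}

\begin{proof}
We maintain a solution $X$, initially $A$, and improve it as follows.

Subdivide every edge $uv$ of the planar graph $G[A-X]$ into halves of lengths
$\ell_u/2$ and $\ell_v/2$, and apply (F1) with diameter $1/\delta$. Let $Y$ be
the set of vertices $v\in A-X$ whose ball of radius $\ell_v/2$ is cut. We
obtain a partition of $A-X$ into parts of bounded radius, called clusters, and
every edge between two clusters has an end in $Y$. After an expected constant
number of trials, $c(Y)=O(\vol(A))$.

Start with the family of parts formed by the clusters and the single vertices
of $X$. Fix an orientation of its quotient with out-degrees at most $7$, and
number the out-neighbors of each node. Declare all vertices of $X$
\DEF{chosen}. We thin out the chosen vertices in three steps.

First, for $i=1,\dots,7$, split the edges of the current quotient into $14$
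star forests, and merge the stars of one forest into single parts. A vertex
stays chosen if it has no $i$th out-neighbor or now lies in the same part as
that out-neighbor. For one of the forests this keeps at least $1/14$ of the
cost of the chosen vertices. Afterwards, every chosen vertex lies in the same
part as all its out-neighbors.

Second, color the quotient properly with $8$ colors. Keep the parts of the
color that carries the largest chosen cost, and dissolve the other parts.
Vertices outside the kept parts are no longer chosen. If a cluster outside the
kept parts is adjacent to a chosen vertex, then that vertex is one of its
out-neighbors.

Third, for $i=1,\dots,7$, temporarily add each outside cluster to the part of
its $i$th out-neighbor, if that out-neighbor is a chosen vertex. Color the
resulting quotient properly with $8$ colors, and again keep only the best
color.

Let $X'$ be the final set of chosen vertices. Then
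$c(X')\geqslant\varepsilon c(X)$, where $\varepsilon=14^{-7}8^{-8}$. The kept
parts have bounded radius and are pairwise non-adjacent, and each outside
cluster is adjacent to chosen vertices of at most one of them. Hence every
component of $G[(A-X-Y)\cup X']$ lies in a single cluster, or in one kept part
together with adjacent clusters. Its diameter in $G-A_0$ is thus at most an
absolute constant $\Delta$.

Solve each component. The deleted vertices, together with $Y$ and $X-X'$, form
a solution, because planar graphs glued at the single vertex of $A_0$ remain
planar. This solution costs at most $(1-\varepsilon)c(X)+O(\alpha\,\vol(A))$.
So the cost drops by a factor $1-\varepsilon/2$ in each round until it is
$O(\alpha\,\vol(A))$.
\end{proof}

\subsection{Splitting at cutvertices}

\begin{lemma}\label{lem:split}
Let $A$ have diameter at most $\Delta$ in $G$. In polynomial time one can find
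$Y\subseteq A$ with $c(Y)\leqslant4\,\vol(A)$, disjoint sets
$A_1,A_2,\ldots\subseteq A-Y$, and vertices $a_i\notin A_i$, such that:
\begin{enumerate}[(i)]
\item the union of $Y$ and any solutions of the pairs $(A_i,\{a_i\})$ is a
solution of $(A,\varnothing)$;
\item every vertex of $A_i$ is adjacent to $a_i$ or lies on a cycle of $G$
through $a_i$ of length $O(\Delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be a tree of shortest paths from one vertex of $A$ to all the others.
We work in $G[V(T)]$. Let $r(v)\leqslant D:=\Delta+1$ be the length of the path
from the root to $v$. For an edge $uv$ put
$\tau(u,v)=r(u)-r(v)+\ell_v$. This number lies in $[0,\ell_u+\ell_v]$, and it
is $0$ if $u$ is an ancestor of $v$.

Following~\cite{ST}, we label the vertices one at a time, starting with the
root at time $0$. The \DEF{cell} with \DEF{top} $a$ consists of the labeled
vertex $a$ and the unlabeled vertices whose nearest labeled ancestor is $a$. A
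pair $(u,v)$ of adjacent vertices is \DEF{active} while $v$ is unlabeled and
$u,v$ lie in different cells. When it has been active for time $\tau(u,v)$, we
label $v$. If no pair is active, we wait one unit of time and then label any
unlabeled child of a labeled vertex; this is a \DEF{restart}. Let $t(v)$ be the
time at which $v$ is labeled.

Choose a generic $\theta\in(0,1)$ and put $\theta_j=\theta+j$ for
$j\geqslant0$. Let $Y$ be the set of $v\in A$ with
$|t(v)-\theta_j|\leqslant2\ell_v$ for some $j$. By averaging, some $\theta$
gives $c(Y)\leqslant4\,\vol(A)$. For each $j$ and each cell $B$ at time
$\theta_j$, with top $a$, we form one set $A_i$. It consists of the vertices of
$(A-Y)\cap B$ labeled between $\theta_j$ and $\theta_{j+1}$, and $a_i=a$.

For (i), let $uv$ be an edge of $G[A-Y]$ with $t(u)\leqslant t(v)$ and
$v\in A_i$. Suppose $u\notin B$, and let $s<\theta_j$ be the time at which $u$
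and $v$ were separated. Then $\tau(u,v)>0$, so $u$ was not the top of their
common cell. Hence $t(u)$, $t(v)$ and $\theta_j$ all lie in
$[s,s+\ell_u+\ell_v]$. The longer of $u$ and $v$ is then in $Y$, a
contradiction. Thus $u\in A_i\cup\{a_i\}$. If we add the sets $A_i$ in order of
$j$, each is attached to the preceding vertices only at $a_i$. This proves (i).

For (ii), call $v_1,\dots,v_k$ a \DEF{chain} if, for each $h>1$, the pair that
caused the labeling of $v_h$ became active when $v_{h-1}$ was labeled. Let $b$
be the top of the cell of $v_1$ just before $v_1$ was labeled.

\begin{claim}
There are two paths to $v_k$, from $b$ and from $v_1$, which share only $v_k$
and have total length at most $t(v_k)-t(v_1)+2D$. Just before $v_k$ is labeled,
one of them meets the cell of $v_k$ in the tree path from its top to $v_k$, and
the other meets this cell only in $v_k$. If $k>1$, the same holds at every
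moment between the labelings of $v_{k-1}$ and $v_k$.
\end{claim}

\begin{proof}
For $k=1$ take the tree path and the trivial path. Suppose that the labeling of
$p=v_{k-1}$ activated $(u,v_k)$. Then $u$ and $v_k$ were in the cell of $p$,
and exactly one of them lies in the subtree of $p$. Extend the second path down
the tree to that one. Cut the first path back to the lowest common ancestor of
$u$ and $v_k$, and extend it down the tree to the other one. Finally add the
edge $uv_k$. The new paths meet the new cell of $v_k$ as required, and so they
meet every later cell of $v_k$ as required. The total length minus twice the
value of $r$ at the common end has grown by $\tau(u,v_k)=t(v_k)-t(p)$.
\end{proof}

Given $v\in A_i$, trace its chain backwards until we reach a vertex $v_1$ that
is a restart or was labeled before $\theta_j-2D$. The two paths of the claim
have length $O(\Delta)$. If $v_1$ is a restart labeled after $\theta_j$, then
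$b=a$, because of the waiting time. In this case either $v=v_1$ is adjacent to
$a$, or the edge $av_1$ closes the required cycle.

Otherwise let $v_h$ be the first vertex of the chain labeled after $\theta_j$.
The two paths for $v_h$ enter $B$ at $a$ and at $v_h$, and later steps change
them only inside $B$. If $v_1$ is a restart, the edge $bv_1$ closes a cycle
through $a$ and $v$. Suppose that $v_1$ was labeled before $\theta_j-2D$. The
parent $p$ of a labeled vertex $u$ is labeled by time $t(u)+\ell_u+\ell_p$, so
all ancestors of $v_1$ are labeled by time $\theta_j$. Hence the tree paths
from $b$ and from $v_1$ to $a$ avoid $B-a$. One of them leads from the start of
the path that enters $B$ at $v_h$ to $a$, which again gives the required cycle.
\end{proof}

\subsection{Hosts}

Let $a=a_i$, and let $A\subseteq A_i$ have diameter at most $\Delta$ in $G-a$.
We may assume $|A|\geqslant4$. For $v\in A$ let $C_v$ be the cycle or edge
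given by Lemma~\ref{lem:split}(ii). Fix $v_0\in A$, and let $P_v$ be a shortest
$v_0$--$v$ path in $G-a$. Consider the union of $G[A\cup\{a\}]$ with all the
$C_v$ and $P_v$. Each of its edges lies in a subgraph
$C_{v_0}\cup C_u\cup C_v\cup P_u\cup P_v\cup G[\{u,v,a\}]$. These subgraphs
have no cutvertex, have length $O(\Delta)$, and all contain $C_{v_0}$. Hence
any two edges of the union lie in a $2$-connected subgraph of it of length
$O(\Delta)$.

Subdivide every edge of the union by a new vertex, its \DEF{midpoint}. Give
length $0$ to $a$ and to the midpoints, give cost $0$ to all vertices outside
$A$, and divide all lengths by a suitable absolute constant. We obtain a graph
$H$, the \DEF{host} of $(A,\{a\})$, with the following property:
\begin{itemize}
\item[(H)] any two vertices are joined by a path of length at most $1$ that
avoids any prescribed third vertex.
\end{itemize}
Sections~\ref{sec:corr}--\ref{sec:belt} make $H$ planar without deleting $a$ or
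a midpoint. In those sections $\ell$ denotes the new lengths. Since $L$ is
chosen last, the original vertices of any subgraph of bounded length have total
$x$-value at most $1/2$.

Let $T$ be a shortest-path tree of $H$, rooted at a midpoint adjacent to $a$. A
path of $T$ is \DEF{vertical} if it descends from one of its ends. Vertical
paths are shortest paths and have length at most $1$. An edge $e$ outside $T$
is a \DEF{chord}, and $Z_e$ is its fundamental cycle. The midpoint of a chord is
the one of its ends that is a midpoint. All cycles of $H$ are induced. When a
fundamental cycle $Z$ is fixed, the \DEF{leg} of a vertex $v$ is the tree path
from $v$ to $Z$, and $\pi(v)$ is its end on $Z$. Legs have length at most $2$.

For each set $\z$ of at most two vertices, and any two vertices connected in
$H-\z$, fix a shortest path between them in $H-\z$ with as few chords as
possible. These paths are \DEF{canonical}. A \DEF{basic path} is an edge, a
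path of $T$, or a canonical path of length at most $201$.

The remaining constants are chosen in this order: the absolute integer constant
$\omega$ of Lemma~\ref{lem:var}; then $m=4\omega+1000$ and $\kappa=3000m$; then
large integers $M$ and $L_0$; and finally $L$.

%======================================================================
\section{Cutting corridors}\label{sec:corr}

\subsection{The sweep}

The \DEF{oscillation} at $v$ of a real function on edges is the largest
difference between its values on two edges at $v$. We maintain \DEF{residual
lengths} $\ell'\leqslant\ell$, initially equal to $\ell$, and a set of
\DEF{dead} vertices, initially empty.

Let $P=p_0\dots p_k$ be a vertical path with top $p_0$ and $k\geqslant2$. The
components of $T-E(P)$ containing $p_0$ and $p_k$ are the \DEF{upper} and
\DEF{lower class}. The other vertices form the \DEF{region}. An edge from the
region to the upper class is an \DEF{entry}, and one to the lower class is an
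\DEF{exit}. Suppose that each edge with an end in the region has a real
\DEF{level} $f(e)$. For $v$ in the region, let $J_v$ be the smallest interval
containing the levels of the edges at $v$. We call $(P,f)$ a \DEF{corridor}
with \DEF{spine} $P$ if:
\begin{enumerate}[(C1)]
\item $|J_v|\leqslant\ell'_v$ for every vertex $v$ of the region outside $P$;
\item $J_{p_i}=[f(p_{i-1}p_i),f(p_ip_{i+1})]$ and
$\ell_{p_i}\leqslant|J_{p_i}|\leqslant1$ for $0<i<k$;
\item entries have level at most $0$, and exits have level at least $\kappa$.
\end{enumerate}
These are difference constraints, so a shortest-path computation finds $f$ if
it exists.

The \DEF{core} is the interval $[\kappa/3,2\kappa/3]$, and the \DEF{window} is
the set of levels within $25$ of the core. Let $W$ be the set of vertices of
the region whose interval meets the window. The levels in the initial segment
of $J_{p_i}$ of length $\ell_{p_i}$ are \DEF{reserved}, and all other levels
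are \DEF{free}. The reserved levels have measure at most $1$. The \DEF{cut} at
level $t$ is the set of vertices $v\notin P$ of the region with $t\in J_v$.

The \DEF{sweep} examines every vertical path once. Paths whose top is more
edges away from the root come first, and among paths with the same top, those
with fewer edges come first. If the path has no dead vertex and is the spine of
a corridor, one such corridor is \DEF{treated} as follows.
\begin{itemize}
\item Fix $100$ intervals of length $2$ in the core, at mutual distance at
least $m$. In each of them, choose a cheapest cut among the free levels that
are not the level of an edge.
\item For every vertex $v\notin P$ of the region, subtract from $\ell'_v$ the
measure of the free core levels in $J_v$.
\item Declare the vertices of $W-V(P)$ dead.
\end{itemize}
The graph $H$ itself is not changed. Let $D_1$ be the union of all chosen cuts.
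By averaging, the cuts of one corridor cost at most the decrease of
$\sum_vc_v\ell'_v$. Therefore
\begin{equation}\label{eq:D1}
c(D_1)\leqslant\sum_{v}c_v\ell_v .
\end{equation}
Moreover, $D_1$ contains no vertex of length $0$.

\begin{lemma}\label{lem:reroute}
Let $U_0$ be a union of at most $7$ canonical paths of length at most $201$,
and let $K$ be a Kuratowski subgraph of $(H-D_1)\cup U_0$. Then $K$ contains a
set $Q$ of chords such that $T\cup Q$ is non-planar, and the core of every
treated corridor has an interval of length $m/2$ containing no level of an edge
of $Q$.
\end{lemma}

\begin{proof}
We go through the treated corridors in reverse order, each time rerouting $K$
along part of the spine. Consider a corridor $(P,f)$. The spines used so far
were treated later, so they avoid its cuts, whose vertices are dead.

If a canonical path of $H-\z$ contains two vertices of one component of $P-\z$,
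then it follows $P$ between them. So it has at most four maximal subpaths
outside $P$, and by (C1) each of these meets at most one of the $100$ cuts.
Thus $K$ meets at most $28$ of the cuts. Since $K$ has at most six branch
vertices, there are consecutive chosen levels $t<t'$ such that $K$ avoids both
cuts and has no branch vertex in $B=\{v:J_v\subseteq(t,t')\}$.

In $K$, the only possible neighbors of $B$ are the two spine vertices whose
intervals contain $t$ and $t'$. Every cycle of $K$ has at least three branch
vertices. So $K$ either misses $B$ or meets it in the interior of a single path
between these two spine vertices. Replace that path by the spine. This adds no
chord, and it leaves no chord with level in $(t+1,t'-1)$.
\end{proof}

The next lemma shows in what sense the subtracted length is dispensable.

\begin{lemma}\label{lem:flat}
Let $(P,f)$ be about to be treated. Let $g$ be a function on the edges incident
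with $W$, with values in an interval of length $8$ and with oscillation at most
$\ell'_v$ at each $v\in W-V(P)$. Assume one of the following:
\begin{enumerate}[(a)]
\item at each $p\in W\cap V(P)$, the oscillation of $g$ is at most $\ell_p$;
\item at each $p\in W\cap V(P)$, the oscillation of $g$ is at most $1$, and $g$
is smallest on the upper spine edge and largest on the lower one.
\end{enumerate}
Then $g$ can be changed on the edges with level in the window, staying in the
same interval, so that the same hypotheses hold for the new residual lengths.
In case (a) the values on the spine are unchanged.
\end{lemma}

\begin{proof}
Let $\mu(t)$ be half the measure of the free levels between $t$ and the core.
In case (a), let $\gamma$ be the continuous function with $\gamma(f(e))=g(e)$
for the spine edges $e$ incident with $W$, which is linear on the reserved
segment of each $p\in W\cap V(P)$ and has slope $0$ elsewhere. In case (b), let
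$\gamma$ be the constant $g(e_0)$, where $e_0$ is a spine edge with level in
the core. The functions $\gamma\pm\mu$ are $1$-Lipschitz. Put
\[
g'=\mathrm{median}\bigl(g,\ (\gamma-\mu)\circ f,\ (\gamma+\mu)\circ f\bigr).
\]
Then $g'$ lies between $g$ and $\gamma\circ f$. Outside the window
$\mu\geqslant12$, so $g'=g$ there.

The oscillation of a median is at most the largest of the three oscillations.
This settles the vertices outside $P$ whose interval misses the core. If $J_v$
meets the core, the oscillation of $g'$ at $v$ is at most the variation of
$\gamma$ on $J_v$ plus $2\max_{J_v}\mu$. This is at most the measure of the
levels in $J_v$ that are reserved or outside the core, and hence at most the
new value of $\ell'_v$.

Now let $p$ be a spine vertex. In case (a), $g'=g$ on the spine, and the values
of $\gamma\circ f$ at $p$ lie between the values of $g$ on the two spine edges.
So the oscillation at $p$ does not grow. In case (b), if $p$ is above $e_0$,
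then $g'=\max(g,\gamma-\mu\circ f)$ at $p$. This is non-decreasing in both $g$
and $f$, so the order required in (b) is kept. The case where $p$ is below
$e_0$ is symmetric.
\end{proof}

\subsection{Rings}

Let $Z=Z_e$ be a fundamental cycle. A \DEF{ring} on $Z$ is a map $\varphi$ from
$E(H)$ to a circle of circumference greater than $12$, together with an arc
$I_v$ for each vertex $v$ that contains the values of the edges at $v$. We
require $|I_v|\leqslant\ell_v$ for $v\notin Z$. For $v\in Z$, the arc $I_v$ must
have length at most $1$ and run from the value of one edge of $Z$ at $v$ to the
value of the other. These arcs must tile the circle in the order of $Z$.

The \DEF{extent} of a subpath of $Z$ is the total length of the arcs of its
vertices. Legs have length at most $2$. So for each edge $h=uv$, exactly one
path of $Z$ between $\pi(u)$ and $\pi(v)$ has extent at most $6$. This path,
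which may be trivial, is the \DEF{span} of $h$.

\begin{lemma}\label{lem:noring}
There is no ring on $Z$ of circumference $3\kappa$ together with a set $F$ of
edges such that:
\begin{enumerate}[(i)]
\item the spans of the edges of $F$ cover $V(Z)$;
\item every treated corridor with spine in $Z$ has a core level $t^*$ at
distance more than $4$ from the level of every edge of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that they exist. For $h=uv$ let $T_h$ be the tree path between $\pi(u)$
and $\pi(v)$. Consider a corridor as in (ii), with spine $P$. Let $p^*$ be a
spine vertex whose interval contains $t^*$, and let $P^\circ$ be the set of
spine vertices whose interval meets $[3,\kappa-3]$. For every $h\in F$,
\begin{equation}\label{eq:tri}
T_h\supseteq P,\quad\text{or}\quad T_h\subseteq P-p^*,\quad\text{or}\quad
T_h\cap P^\circ=\varnothing .
\end{equation}
Indeed, if an end $u$ of $h$ is in the region, then $J_{\pi(u)}$ is within
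distance $1$ of $f(h)$. So the second alternative holds if both ends are in the
region, and the third holds if $h$ is an entry or an exit. The third also holds
if both ends are in the same class, and the first holds if they are in
different classes.

Let $r(v)$ be the length of the tree path from the root to $v$. Throughout the
sweep there is a function $\psi$ on $E(H)$ with oscillation at most $\ell'_v$
at every vertex $v$, such that $\psi(uv)=r(u)$ whenever $u$ is the parent of $v$
and neither is dead. Initially we take $\psi(uv)=\min(r(u),r(v))$, and
Lemma~\ref{lem:flat}(a) maintains these properties.

We show that the following invariant also holds throughout: $Z$ has no dead
vertex, and $Z$ carries a ring $\varphi$ for the residual lengths, with
circumference $3\kappa$ and with the given spans.

\begin{claim}\label{cl:sweep}
Assume the invariant. If all proper subpaths of a vertical path
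$P'\subseteq Z$ have been examined, then $P'$ has extent at most $\kappa+50$.
\end{claim}

\begin{proof}
Otherwise choose $P\subseteq P'$ whose interior has extent between $\kappa+20$
and $\kappa+21$, leaving extent more than $6$ of $P'$ on each side of $P$. On
the edges incident with the region of $P$, lift $\varphi$ to a real function
that is $0$ on the first edge of $P$ and increases along $P$. The span of an
entry lies in $P'$ and so contains the top of $P$. Hence entries have value at
most $7$. Similarly, exits have value at least $\kappa+13$.

Consider the weighted digraph of the difference constraints (C1) and (C2). It
has no negative cycle, because $\psi$ satisfies all the constraints. The
function $\varphi$ violates only the lower bounds $\ell_p\leqslant|J_p|$, and
by at most $1$ in total. So every path from an entry to an exit has weight at
least $\kappa$, and the distance from the set of entries defines a corridor.
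Residual lengths only decrease, so $P$ was the spine of a corridor when it was
examined. Thus some corridor with spine $P$ was treated.

Take $h\in F$ whose span contains the vertex $p^*$ of that corridor. The span
lies in $P'$, so it equals $T_h$. By~\eqref{eq:tri} it contains $P$. This is
impossible, since its extent is at most $6$.
\end{proof}

The path $Z-e$ is the union of two vertical paths, and
$3\kappa>2(\kappa+50)$. So, as long as the invariant holds, some vertical
subpath of $Z$ has not been examined. It therefore suffices to show that
treating a corridor $(P,f)$ preserves the invariant.

\smallskip\noindent\emph{Case 1.} Both ends of $e$ are in the region. Then $Z$
lies in the region, and all its vertical subpaths have been examined. As just
noted, this cannot happen.

\smallskip\noindent\emph{Case 2.} The chord $e$ joins the two classes. Then
$P\subseteq Z$, and $Z$ has no other vertex in the region. Take $h\in F$ whose
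span contains $p^*$. If the span is $T_h$, it contains $P$ by~\eqref{eq:tri}.
Otherwise $p^*$ is not interior to $T_h$, and $T_h$ has extent at least
$3\kappa-6$. By Claim~\ref{cl:sweep}, $T_h\not\subseteq P$. So $T_h$ misses
$P^\circ$. In both situations the span contains $P^\circ$. The legs of the
vertices of $W$ are vertical and end in $P^\circ$, so the values of $\varphi$
at $W$ lie in an arc of length $8$. Apply Lemma~\ref{lem:flat}(b). Extents
change by at most $16$, so the spans do not change.

\smallskip\noindent\emph{Case 3.} Neither of the above holds. Then no vertex of
$Z$ has an interval meeting $[3,\kappa-3]$. Any two vertices of $W$ are joined
by a tree path that avoids $Z$, so the values of $\varphi$ at $W$ lie in an arc
of length $4$. Apply Lemma~\ref{lem:flat}(a).

\smallskip
In Cases 2 and 3 no vertex of $Z$ dies, and the invariant is preserved.
\end{proof}

We also need a way to construct rings. Draw $Z$ as a convex polygon, and let
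$o$ be an interior point that lies on no segment $\pi(u)\pi(v)$ with
$uv\in E(H)$. The \DEF{$o$-arc} between two vertices of $Z$ is the path of $Z$
that their segment cuts off from $o$. An \DEF{excursion} is a walk with both
ends on $Z$ and with a non-empty interior outside $Z$. Follow the polygonal
line through the points $\pi(v)$ of an excursion, and measure its argument
around $o$ continuously. The excursion \DEF{passes} $y\in Z$ if some value of
the argument of $y$ lies strictly between the initial and the final argument.

\begin{lemma}\label{lem:girdle}
For such $Z$ and $o$, one of the following exists:
\begin{enumerate}[(i)]
\item a ring on $Z$ of circumference $3\kappa$ whose spans are $o$-arcs;
\item a \DEF{girdle}: a connected subgraph of length at most $4\kappa$ and
maximum degree at most $10$, whose excursions pass all but at most $3\kappa$
vertices of $Z$.
\end{enumerate}
The girdles can be taken from a list computable in polynomial time.
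\end{lemma}

\begin{proof}
Orient $Z$, and draw a ray from $o$ through the interior of the side $e$.
Replace each edge whose segment crosses the ray by two pendant edges: a
\emph{start} edge at its end after the ray, and a \emph{finish} edge at its end
before the ray. A \emph{move} goes from an edge to another edge at a common
vertex $v$. It costs $\ell_v$ if $v\notin Z$. If $v\in Z$, it costs $0$ when it
begins with the outgoing edge of $Z$ or ends with the incoming edge of $Z$, and
it costs $1$ otherwise. Let $d(g)$ be the least cost of reaching the edge $g$
from a start edge.

If $d\geqslant3\kappa$ on all finish edges, then $\min(d,3\kappa)$, read modulo
$3\kappa$, is a ring as in (i).

Otherwise take a cheapest sequence of moves from a start edge to a finish edge,
with as few moves as possible. It has at most one move at each vertex outside
$Z$, and at most two at each vertex of $Z$. Restore its first and last edges,
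and extend it to $Z$ by legs at both ends. This walk crosses the ray twice in
the same direction, so it travels once around $o$. For each $y\in Z$, it gets
from before $y$ to after $y$ either by an excursion that passes $y$ or by a
move of cost $1$ at $y$. There are fewer than $3\kappa$ such moves, so the walk
together with $Z$ is a girdle.

The construction depends only on which segments cross the ray. That is
determined by the position of $o$ in the arrangement of lines through pairs of
vertices of $Z$, for which there are polynomially many possibilities.
\end{proof}

%======================================================================
\section{Equators and belts}\label{sec:eq}

\subsection{Deleting two vertices}

Let $\z=\{z_1,z_2\}$ be a pair of vertices of $H$, called \DEF{poles}, and let
$d_\z$ be the distance in $H-\z$. For $v\notin\z$, take the canonical paths
from $v$ to $z_1$ in $H-z_2$ and from $v$ to $z_2$ in $H-z_1$. Their vertices
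other than the poles form the \DEF{rung} at $v$. By (H), the rung is a connected
set adjacent to both poles, and it lies within $d_\z$-distance $1$ of $v$.

Each component $C$ of $H-\z$ gets an \DEF{equator} $\Gamma_C$. Compute a minimum
cycle basis of $C$. If it has a cycle of length at least $20$, then $\Gamma_C$
is such a cycle. Otherwise $\Gamma_C$ is a shortest path between two vertices
at maximum distance in $C$. In both cases, distances along $\Gamma_C$ agree
with $d_\z$; for cycles this is (F2).

Let $\mathcal L$ be the list of all basic paths, all girdles from
Lemma~\ref{lem:girdle}, all equators, and all subpaths of equators. We test the
planarity of every union of at most $L_0$ members of $\mathcal L$ that each
have length at most $L_0$. This takes polynomial time. A non-planar union gives
a violated covering inequality, so from now on all these unions are planar.

The next lemma is a local form of the coarse description of graphs without a
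fat star minor~\cite{GP}.

\begin{lemma}\label{lem:equator}
Every vertex of $C$ is within distance $200$ of $\Gamma_C$, and within distance
$4$ if $\Gamma_C$ is a cycle.
\end{lemma}

\begin{proof}
Write $d=d_\z$ and $\Gamma=\Gamma_C$. Let $d(v,\Gamma)>4$, and let $y$ be a
vertex of $\Gamma$ nearest to $v$. We first show that $\Gamma$ is a path and
that $y$ is within $4$ of one of its ends. Otherwise choose three vertices at
distance in $[3,4)$ from $y$: two on $\Gamma$, on opposite sides of $y$, and one
on a shortest path to $v$. They are at mutual distance at least $3$, so their
rungs are disjoint. A shortest path from $y$ to one of them avoids the rungs at
the other two. These three paths, stopped just before their rungs, form a
connected set adjacent to all three rungs. With the poles we get a $K_{3,3}$
minor in a tested subgraph, a contradiction.

It remains to consider a path $\Gamma$, with ends $u$ and $u'$, and a vertex $v$
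with $d(v,\Gamma)>200$. Then $d(u,u')>200$, and we may assume that $y$ is within
$4$ of $u$. Choose $q\in\Gamma$ with $d(u,q)\in[50,51)$. Let $E^*$ be the set of
edges that leave $B=\{w:d(u,w)<50\}$ and have an end within $10$ of $q$.

Suppose an edge leaves $B$ and has an end $w$ within $25$ of $q$. The vertices
of $\Gamma$ nearest to $w$ are far from both ends, so $d(w,\Gamma)\leqslant4$.
It follows that $d(w,q)\leqslant10$, and the edge is in $E^*$. Hence every cycle
of length less than $20$ has an even number of edges in $E^*$. These cycles
generate the cycle space of $C$, so every closed walk uses $E^*$ an even number
of times.

Now go from $v$ to $y$ by a shortest path, then along $\Gamma$ to $u'$, and back
to $v$ by a shortest path. The first leg of this walk stays more than $10$ away
from $q$, because $y$ is a nearest vertex of $\Gamma$ for each of its vertices.
The second has exactly one edge in $E^*$. The third stays more than $100$ away
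from $u$, because $d(v,u')\leqslant d(u,u')$ and $d(v,u)>200$. So the walk uses
$E^*$ exactly once, a contradiction.
\end{proof}

The \DEF{position} of $v\in C$ is a fixed vertex of $\Gamma_C$ nearest to $v$.
The positions of adjacent vertices are within $401$ of each other, and within
$9$ if $\Gamma_C$ is a cycle. We call $C$ a \DEF{belt} if $H-\z$ is disconnected
and $\Gamma_C$ is a cycle of length at least $100M$. A subgraph \DEF{omits} an
arc of $\Gamma_C$ if none of its vertices in $C$ has its position on that arc.

\subsection{Long subgraphs that remain planar}

Suppose that an arc of length at least $M/4$, the \DEF{gap}, has been chosen on
the equator of each belt. The \DEF{rail} of a belt is its equator minus the gap.
The rail of any other component is its whole equator. An \DEF{atom} is a basic
path, a girdle of $\mathcal L$, or a rail. Rails can be arbitrarily long.

\begin{lemma}\label{lem:atoms}
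If $M$ and then $L_0$ are chosen large enough, every union of at most
$4000\kappa$ atoms is planar.
\end{lemma}

\begin{proof}
Call a rail \emph{moderate} if it is a cycle and $H-\z$ is disconnected, where
$\z$ is its pair of poles. A moderate rail has length less than $100M$. We
eliminate the other rails one at a time. Each step replaces one rail by
boundedly many members of $\mathcal L$ of bounded length, in such a way that
planarity of the new union implies planarity of the old one. In this proof,
``bounded'' means bounded independently of $M$ and $L_0$. The final union is one
of those tested.

Let the rail to be eliminated belong to the component $C$ of $H-\z$, and let $U$
be the union of the other subgraphs. We claim that $U\cap C$ is covered by
boundedly many $d_\z$-balls of bounded radius. This is clear for a connected
subgraph of bounded length and degree. Other rails with poles $\z$ miss $C$.
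Consider a rail with poles $\z'\neq\z$, where $z_1\notin\z'$, say. Each of its
vertices outside $\z$ has a path of length at most $1$ to $z_1$ that avoids
$z_2$. If this path meets $\z'$, the vertex is within $d_\z$-distance $1$ of
$\z'-\z$. The remaining vertices are within $d_{\z'}$-distance $1$ of $z_1$. So
they lie on a subpath of their equator of bounded length, which $\z$ breaks into
at most three pieces. The claim follows.

If $\Gamma_C$ is a cycle and $H-\z$ is connected, add to $U$ a basic path in $C$
from each component of $U-\z$ to $\Gamma_C$. If $U$ misses $C$, we simply drop
the rail. Otherwise \emph{mark} boundedly many subpaths of $\Gamma_C$, of
bounded length and at mutual distance at least $10$, that contain every vertex
of $\Gamma_C$ within $2000$ of $U\cap C$. (If this would take all of $\Gamma_C$,
the rail has bounded length and there is nothing to do.) As $M$ is large, the
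gap of a belt contains an unmarked vertex.

Unmarked ends of the rail are pendant paths of the union and can be dropped.
Every other unmarked stretch of the rail is the interior of a path between two
marked vertices $t$ and $t'$, and its vertices have degree $2$ in the union.
Delete each such stretch, and add the rungs at $t$ and $t'$ with their edges to
the poles. This is the new union. Assume that it is planar.

Contract the rung at $t$, together with the marked vertices of the rail within
distance $1$ of $t$, to a single vertex, still called $t$. This vertex is
adjacent to both poles and to at most one other vertex. So in every embedding,
$z_1tz_2$ lies on a face. Do the same at all ends. It suffices to add the edges
$tt'$ one by one while keeping the graph planar.

Positions change by at most $401$ along an edge. So, once the poles are deleted,
different marked subpaths lie in different components. If $t$ and $t'$ lie in
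different components at their turn, embed the component of $t'$ together with
the poles so that $z_1t'z_2$ is on the outer face. Insert this drawing into a
face of the rest of the graph that contains $z_1tz_2$, and draw $tt'$.

The only remaining case is the last edge when $\Gamma_C$ is a cycle and $H-\z$
is connected. Then the graph minus $\{z_1,t,z_2,t'\}$ is connected. So one side
of the cycle $z_1tz_2t'$ is a face, and $tt'$ can be drawn in it.
\end{proof}

%======================================================================
\section{A planarity criterion}\label{sec:crit}

\begin{proposition}\label{prop:crit}
Let $Q$ be a set of chords such that:
\begin{enumerate}[(i)]
\item the core of every treated corridor has an interval of length $m/2$
containing no level of an edge of $Q$;
\item for every belt, the ends of the edges of $Q$ omit an arc of length $M$.
\end{enumerate}
Then $T\cup Q$ is planar.
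\end{proposition}

The proof takes up this section. Let $Q$ be an inclusion-wise minimal
counterexample, and let $N=\bigcup_{e\in Q}Z_e$. By minimality, $N$ is
$2$-connected and non-planar, and $N\cap T$ is a tree. In any $2$-separation of
$N$, one side together with any path through the other side is non-planar. If
that other side had a cycle, the path could avoid a chord of the cycle, contrary
to minimality. So that side is a path. Therefore $N$ is a subdivision of a
$3$-connected graph.

Fix a belt with poles $\z$. From each vertex of $N-\z$, a vertical path of
$H-\z$ leads down to an end of a chord in $Q$ or to the parent of a pole. By
(ii), $N$ therefore omits an arc of length $M/4$, and we take this arc as the
gap. Call a subgraph \DEF{$s$-small} if it is contained in a union of $s$ basic
paths and rails. Lemma~\ref{lem:equator} gives:
\begin{itemize}
\item[(P)] for every pair $\z$, two vertices of $N$ in the same component of
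$H-\z$ are joined in $H-\z$ by a $3$-small path.
\end{itemize}
Every subgraph that we embed below is planar by Lemma~\ref{lem:atoms}.

\subsection{The two sides of a fundamental cycle}

Fix $e\in Q$ and let $Z=Z_e$.

\begin{lemma}\label{lem:chain}
Each $h\in Q-e$ lies in a $7$-small tied subgraph $O_h$ with at least three
attachments. Any two chords of $Q-e$ are the ends of a sequence
$h_0,\dots,h_k$ in $Q-e$ in which any two consecutive terms lie in a $28$-small
tied subgraph with at least three attachments.
\end{lemma}

\begin{proof}
Take $h$ and the legs of its ends. Let $w$ be the midpoint of $h$, and let
$y=\pi(w)$. By (H), a basic path from $w$ that avoids $y$ reaches $Z$ at a
second vertex $y'$. If $w$ is connected to $Z$ in $N-\{y,y'\}$, then (P) gives a
third attachment. Otherwise $w$ lies on a subdivided edge of $N$ between $y$ and
$y'$, and the interiors of the two $y$--$y'$ paths of $Z$ are connected in
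$N-\{y,y'\}$. Then (P) gives an excursion between these interiors, which meets
or overlaps the bridge containing $h$. This defines $O_h$.

Consider all tied subgraphs of the form $O_h\cup O_{h'}$, where $h=h'$ is
allowed. Join two of them if their sets of attachments overlap. Two that share
some $O_h$ are joined. Each bridge of $N$ is the union of its chords and their
legs, so the subgraphs $O_h$ of its chords lie in one component of this
auxiliary graph, and together they contain all its attachments. By (T2) and
(T3), the auxiliary graph is connected. A path in it gives the sequence.
\end{proof}

\begin{lemma}\label{lem:var}
There is an absolute constant $\omega$ such that, for every ring on $Z$ and
every $200$-small tied subgraph $U$, the edges of the bridges of $U$ have their
values in an arc of length at most $\omega$.
\end{lemma}

\begin{proof}
For each bridge, the union of the arcs $I_v$ of its vertices outside $Z$ is
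connected. If these unions are disjoint for two bridges, then the bridges do not
overlap, because the arcs of $Z$ tile the circle in order. So the union of $I_v$
over all $v\in U-V(Z)$ is connected, and we only have to bound its measure.

A basic path contributes at most $201$. Consider a rail with poles $\z$. If the
leg of a vertex $v$ meets $\z$, then $I_v$ is within $2$ of the arc of a pole.
The other vertices of the rail are within $d_\z$-distance $2$ of $Z-\z$, which
has at most two components, each of length at most $2$. These vertices therefore
lie on two subpaths of the equator, each of length $O(1)$.
\end{proof}

\begin{lemma}\label{lem:sides}
The set $Q-e$ has a $2$-coloring with the following property. Two chords of
$Q-e$ in a $100$-small tied subgraph $U$ have the same color if and only if they
lie on the same side of $Z$ in the embeddings of $Z\cup U$.
\end{lemma}

\begin{proof}
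If not, there is a cyclic sequence of chords $h_i\in Q-e$ and of $100$-small
tied subgraphs $U_i$ containing $h_i$ and $h_{i+1}$, such that an odd number of
the $U_i$ put their two chords on opposite sides. Add $O_{h_i}$ and
$O_{h_{i+1}}$ to $U_i$. It stays tied and is $200$-small.

An \emph{object} is a tied subgraph with at least three attachments that is
contained in a union of $1000\kappa$ atoms. Its \emph{hull} is the interior of
the convex hull of its attachments. Let $\Omega$ be the union of all hulls. By
(T1), each object has two assignments of its bridges to the sides of $Z$. If two
hulls meet, the union of the two objects is tied, and this matches their
assignments. The matchings are consistent on triple intersections, because the
union of $Z$ and three objects is planar. They therefore define a double cover
of the open set $\Omega$.

Choose a point in the hull of each $O_{h_i}$, and join consecutive points by
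segments. The $i$th segment lies in the hull of $U_i$. The resulting closed
curve does not lift to a closed curve of the double cover, so it is not
null-homologous in $\Omega$. Hence it has non-zero winding number around some
point $o\notin\Omega$. This point is inside the polygon, and every ray from $o$
meets the hull of some $U_i$.

\begin{claim}\label{cl:hull}
Let $U$ be tied and contained in a union of $900\kappa$ atoms. Then $o$ is not
in the closed convex hull of the points $\pi(v)$, where $v$ ranges over the
vertices of the bridges of $U$.
\end{claim}

\begin{proof}
Otherwise, after adding three legs to $U$, the point $o$ is in the closed convex
hull of the attachments. Since $o\notin\Omega$, it lies on the open segment
between two attachments. This segment meets the hull of some $U_i$, which thus
has attachments strictly on both sides of the segment. Then $U\cup U_i$ is an
object whose hull contains $o$, a contradiction.
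\end{proof}

In particular, $o$ lies on no segment $\pi(u)\pi(v)$ with $uv\in E(H)$, so
Lemma~\ref{lem:girdle} applies. For $U$ as in the claim, let its \emph{shadow}
be the union of the $o$-arcs between its attachments. This is a path of $Z$
whose ends are attachments, and it is seen from $o$ under an angle of less than
$180$ degrees. Every $y\in Z$ is interior to the shadow of some $U_i$, namely
one whose hull meets the ray from $o$ through $y$.

Suppose first that Lemma~\ref{lem:girdle} gives a girdle. By
Claim~\ref{cl:hull}, an excursion of the girdle that passes $y$ has $y$ in the
interior of its shadow. Take the union of these excursions and of at most
$3\kappa$ subgraphs $U_i$ for the vertices that are not passed. Split this union
into the components of its overlap graph. Claim~\ref{cl:hull} applies to each
component, and every vertex of $Z$ is interior to the shadow of one of them.
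Take an inclusion-wise maximal shadow, and a second shadow that has one of its
ends in its interior. The ends of these two shadows alternate on $Z$. This
contradicts (T2).

So there is a ring of circumference $3\kappa$ whose spans are $o$-arcs. Let $F$
be the set of edges of the bridges of all the $U_i$. Let $y\in Z$ be interior to
the shadow of $U_i$. As $U_i$ is tied, one of its bridges has attachments on both
sides of $y$ in the shadow. By Claim~\ref{cl:hull}, the span of some edge of that
bridge contains $y$. Thus the spans of $F$ cover $V(Z)$.

Finally, consider a treated corridor with spine in $Z$. Give each edge its level
if it has a level in $(0,\kappa)$, and the value $0$ otherwise. Modulo $\kappa$,
this is a ring on $Z$. Let $t^*$ be the center of the interval in
Proposition~\ref{prop:crit}(i). Each $U_i$ contains a chord of $Q$, so by
Lemma~\ref{lem:var} every level of an edge of $F$ is at distance at least
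$m/4-\omega>4$ from $t^*$. This contradicts Lemma~\ref{lem:noring}.
\end{proof}

\subsection{Comparing two cycles}

Fix such a coloring for each $e\in Q$. Say that $e$ \DEF{separates} two other
chords of $Q$ if it gives them different colors.

Let $e_1,e_2\in Q$, and suppose that $Z_1=Z_{e_1}$ and $Z_2=Z_{e_2}$ share an
edge. Their union $\Theta$ consists of three paths $P_0,P_1,P_2$ between two
vertices $u$ and $v$, where $Z_i=P_0\cup P_i$ and $e_i\in P_i$. Bridges for
$\Theta$ are defined as for cycles. Call a third chord $h\in Q$ \DEF{good} if
exactly one of the following holds: $e_1$ separates $h$ and $e_2$; $e_2$
separates $h$ and $e_1$.

\begin{lemma}\label{lem:theta}
Suppose that, in some $28$-small subgraph, the $\Theta$-bridge containing $h$
has an attachment in the interior of $P_0$. Then $h$ is good.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:chain} to $Z_1$. We get $h=h_0,\dots,h_k=e_2$ and tied
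subgraphs $U_j$ containing $h_j$ and $h_{j+1}$. Call a bridge \emph{plain} if
neither it nor its attachments meet the interior of $P_1$ or of $P_2$. Let $U_j$
be the first of these subgraphs with a bridge that is not plain.

For $i<j$, the subgraph $U_i$ is tied for $Z_2$ as well. Each of its bridges has
an attachment in the interior of $P_0$, since $U_i$ is tied and has three
attachments. In an embedding of $\Theta\cup U_i$, the chords $h_i$ and $h_{i+1}$
therefore lie in the two faces of $\Theta$ incident with $P_0$. So $e_1$
separates them if and only if $e_2$ does. Hence it suffices to show that $h_j$ is
good.

Let $U$ be the union of $\Theta$, $U_j$ and $U_{j-1}$. For $j=0$, use the
subgraph in the statement in place of $U_{j-1}$. In $U$, the $\Theta$-bridge
containing $h_j$ has an attachment in the interior of $P_0$. So, in an embedding
of $U$, the chord $h_j$ lies in a face of $\Theta$ incident with $P_0$. By
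Lemma~\ref{lem:sides}, it remains to show for $i=1,2$ that $h_j$ and $e_{3-i}$
lie in the same component of the overlap graph of $U$ for $Z_i$.

Let $B_0,\dots,B_n$ be a shortest sequence of consecutively overlapping
$Z_1$-bridges of $U$ such that $h_j\in B_0$ and $B_n$ is not plain. If $n=0$, let
$B$ be the $\Theta$-bridge containing $h_j$, and let $y$ be an attachment of $B$
in the interior of $P_0$. If $n>0$, then $B_n$ has an attachment $y$ strictly
between the extreme attachments of $B_{n-1}$ on $P_0$. In that case let
$B\subseteq B_n$ be a $\Theta$-bridge attached at $y$. In both cases $B$ also has
an attachment in the interior of $P_1$ or of $P_2$.

Let $B'$ be the $Z_i$-bridge containing $B$. Either $B'$ contains $P_{3-i}$ and
has the attachments $u,y,v$, or $B'$ is attached at $y$ and in the interior of
$P_i$. In the second case it overlaps the bridge containing $P_{3-i}$. If $n>0$,
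then $B_{n-1}$ has an attachment in the interior of $P_0$, because it is $B_0$ or
overlaps a plain bridge. So in both cases $B'$ overlaps $B_{n-1}$. The plain
bridges $B_0,\dots,B_{n-1}$ overlap consecutively for both cycles, and the lemma
follows.
\end{proof}

\begin{lemma}\label{lem:four}
Let $e_1,e_2,e_3\in Q$ satisfy $Z_{e_i}=P_0\cup P_i$, where $P_0,\dots,P_3$ are
internally disjoint $u$--$v$ paths. Then exactly one of the three chords
separates the other two.
\end{lemma}

\begin{proof}
At least three of the four paths have their interiors in one component of
$N-\{u,v\}$. Add paths given by (P) that connect these interiors, and call the
resulting graph $U$. In an embedding of $U$, exactly one of the three cycles has
the other two chords on opposite sides. So it suffices to show that, for
$\{i,j,k\}=\{1,2,3\}$, the paths $P_i$ and $P_j$ lie in one component of the
overlap graph of $U$ for $Z_{e_k}$.

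If the interiors of $P_0$ and $P_k$ are connected in $U-\{u,v\}$, some bridge is
attached to both. It equals or overlaps each of the bridges containing $P_i$ and
$P_j$. Otherwise $P_i$ and $P_j$ are both connected to the same one of these two
interiors. Their bridges then have attachments at $u$, at $v$ and in that
interior, so they are equal or overlap.
\end{proof}

\subsection{Building the dual tree}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
We first establish three properties of distinct chords of $Q$.

\smallskip\noindent
(a) \emph{If $e_1$ separates $h$ and $e_2$, then $e_2$ does not separate $h$ and
$e_1$.}

Suppose first that $Z_1$ and $Z_2$ share at most one vertex. By (H), a basic path
from the midpoint of $h$ reaches $Z_1\cup Z_2$ without using that vertex. Say it
first meets $Z_i$. Continue along $Z_i$ to $e_i$. Now $h$ and $e_i$ lie in one
bridge of a $100$-small subgraph for $Z_{3-i}$, so $e_{3-i}$ does not separate
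them.

Suppose next that the two cycles form a graph $\Theta$ as above. If the midpoint
of $h$ is connected to $\Theta$ in $N-\{u,v\}$, use (P). If the path first meets
$\Theta$ in $P_1$ or $P_2$, we argue as before. If it first meets $P_0$, we apply
Lemma~\ref{lem:theta}. If there is no such connection, then $h$ is the only chord
on a subdivided edge of $N$ between $u$ and $v$, and Lemma~\ref{lem:four}
applies.

\smallskip
For a tree edge $g$ of $N$, let $Q_g=\{e\in Q:g\in Z_e\}$.

\smallskip\noindent
(b) \emph{Among any three chords of $Q_g$, one separates the other two.}

If the three pairwise intersections of their cycles coincide, this is
Lemma~\ref{lem:four}. Otherwise one of the cycles leaves the common path of the
other two at an interior vertex. From there it continues in $T$ to its own chord,
so Lemma~\ref{lem:theta} applies.

\smallskip\noindent
(c) \emph{A chord $e\notin Q_g$ does not separate two chords of $Q_g$.}

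Both chords have an end in the component of $T-g$ that misses $Z_e$, and a tree
path in that component joins these ends.

\smallskip
Now create two symbols $e^0,e^1$ for each $e\in Q$. Each chord $e$ defines a
bipartition of all symbols. Its side $i$ consists of $e^i$ and of both symbols of
every chord to which $e$ gives color $i$. By (a), any two of these bipartitions
have a pair of disjoint sides. By (F3), there is a tree $T^*$ with edge set $Q$
that induces them. Only $e$ has $e^0$ and $e^1$ on different sides, so these two
symbols are mapped to the ends of $e$. Hence $e$ separates two chords exactly when
it lies between them in $T^*$.

By (c), each $Q_g$ forms a subtree of $T^*$, and by (b) this subtree is a path.
For each node of $T^*$, take the sum modulo $2$ of the cycles $Z_e$ over the edges
$e$ at that node. These sums generate the cycle space of $N$, since adding them
over one side of $e$ in $T^*$ gives $Z_e$. A chord occurs in the sums at its two
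ends. A tree edge $g$ occurs only in the sums at the two ends of the path $Q_g$.
By (F4), $N$ is planar, a contradiction.
\end{proof}

%======================================================================
\section{Cutting belts}\label{sec:belt}

\subsection{Choosing the cuts}

For a belt $C$, identify positions with numbers in $[0,|\Gamma_C|)$, where
$|\Gamma_C|$ is the length of the equator. If the root of $T$ is in $C$, let its
position be $0$. Let $C^j$ be the set of vertices of $C$ with position in
$[jM,|\Gamma_C|-jM]$. A belt has three disjoint rungs, so its poles have degree at
least $3$, and the root is not a pole. It follows that the vertex $a$, which is
adjacent to the root, is not in $C^1$.

Let $C$ and $C'$ be belts with poles $\z\neq\z'$. We say that $C'$ is \DEF{local}
for $C$ if the set $C'^1\cup(\z'-\z)$ avoids $\z$ and has $d_\z$-diameter at most
$6$. If moreover this set meets $C^2$, then $|C'^1|<|C^1|$.

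\begin{lemma}\label{lem:local}
Of two belts with different pairs of poles, one is local for the other.
\end{lemma}

\begin{proof}
Take $y\in\z-\z'$ and $y'\in\z'-\z$. Some rung of $C'$ avoids $\z$, so $\z'-\z$ has
$d_\z$-diameter at most $2$. Symmetrically, $\z-\z'$ has $d_{\z'}$-diameter at most
$2$. By (H), every $v\notin\z\cup\z'$ has a path of length at most $1$ to $y'$ that
avoids the other vertex of $\z'$. This path either avoids $\z$ or meets $\z-\z'$.
Thus
\begin{equation}\label{eq:either}
d_\z(v,y')\leqslant3\quad\text{or}\quad d_{\z'}(v,y)\leqslant3 .
\end{equation}
By symmetry, assume that the root satisfies the second alternative. The vertices of
$C'^1$ are far from the root in $H-\z'$. So they are not in $\z$, and they satisfy
the first alternative of~\eqref{eq:either}. Hence $C'$ is local for $C$.
\end{proof}

We treat the belts in order of increasing $|C^1|$. Let $H_C$ be the graph obtained
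from $H-D_1$ by deleting the cuts of all belts treated before $C$. Let $i,j$ be
integers with $5\leqslant i<j\leqslant\lfloor|\Gamma_C|/M\rfloor-5$. An
\DEF{$[i,j]$-crossing} is a path in $C$ from a position at most $iM$ to a position
at least $jM$, all of whose positions lie in $[iM-10,jM+10]$. The \DEF{price} of
$[i,j]$ is the least cost of a set of vertices, none a midpoint, that meets all
$[i,j]$-crossings in $H_C$. It is found by a minimum cut computation.

Let $\lambda_C$ be the least number such that there are $30$ pairwise disjoint
intervals $[i,j]$ of price at most $\lambda_C$. The \DEF{cut} $D_C$ of $C$ is the
union of optimal sets for $30$ such intervals. Let $D_2$ be the union of all $D_C$.
Then
\begin{equation}\label{eq:D2}
c(D_2)\leqslant30\sum_C\lambda_C .
\end{equation}

\begin{lemma}\label{lem:omit}
Let $U_0$ be as in Lemma~\ref{lem:reroute}. Every Kuratowski subgraph $K$ of
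$(H_C-D_C)\cup U_0$ omits an arc of $\Gamma_C$ of length $M$.
\end{lemma}

\begin{proof}
Let $\z$ be the poles of $C$. The graph $U_0-\z$ is covered by $21$ paths of length
at most $201$. Each of them meets the range of positions of at most one of the $30$
intervals. So there are three intervals for which $K$ contains no crossing. They
divide the equator into three arcs, each of length at least $M$. No component of
$K-\z$ has positions in two of these arcs, and $K-\z$ has at most two components.
\end{proof}

\begin{lemma}\label{lem:planar}
The graph $H-D_1-D_2$ is planar.
\end{lemma}

\begin{proof}
Combine Lemmas~\ref{lem:reroute} and~\ref{lem:omit}, with $U_0$ empty, and
Proposition~\ref{prop:crit}.
\end{proof}

\subsection{The belt inequalities}

To bound the cost of $D_2$, we first show that a path of $H_C$ cannot get past a
rung without meeting it.

\begin{lemma}\label{lem:rung}
Let $q\in\Gamma_C$ have position $t\in[3M-1,|\Gamma_C|-3M+1]$. Let $P$ be a path in
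$H_C\cap C$ from a position at most $t-30$ to a position at least $t+30$, with all
positions in $[t-40,t+40]$. Then $P$ meets the rung at $q$.
\end{lemma}

\begin{proof}
Suppose not. The rungs at the two ends of $P$ are disjoint, and they are at
distance at least $25$ from $q$. Take a minimal subpath of $P$ between them. One of
its vertices has position within $5$ of $t$, and is thus within distance $9$ of $q$.
Add the canonical path in $C$ from this vertex to $q$, stopped just before the rung
at $q$. We get a connected set that is disjoint from the three rungs and adjacent to
each of them. With the poles $\z$ this gives a $K_{3,3}$ minor. Hence there is a
Kuratowski subgraph $K\subseteq H_C\cup U_0$, where $U_0$ consists of seven canonical
paths, and $V(K)\subseteq C^2\cup\z$.

We check that $K$ omits an arc of length $M$ for every belt $C'$. This is clear if
$C'$ has poles $\z$. Otherwise let $\z'$ be its poles. If $C$ is local for $C'$, then
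$V(K)-\z'$ has $d_{\z'}$-diameter at most $6$, and we are done. Let $C'$ be local for
$C$. If $C'^1$ misses $C^2$, then $K$ misses $C'^1$. If $C'^1$ meets $C^2$, then $C'$
was treated before $C$, and Lemma~\ref{lem:omit} applies.

Now Lemma~\ref{lem:reroute} and Proposition~\ref{prop:crit} give a contradiction.
\end{proof}

Among the intervals of price less than $\lambda_C$, no $30$ are pairwise disjoint. So
there is a set $I_C$ of at most $29$ integers that meets all of them. The \DEF{frame}
$\Phi_C$ consists of:
\begin{itemize}
\item the poles $\z$, and one rung in a component of $H-\z$ other than $C$;
\item the portions of $\Gamma_C$ within $10M$ of position $0$, and within $2M$ of
position $iM$ for each $i\in I_C$;
\item for each multiple of $M/4$ in these portions, the rung at a nearest vertex of
$\Gamma_C$;
\item two \DEF{guard rungs}, at vertices of $\Gamma_C$ nearest to the positions $3M$
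and $|\Gamma_C|-3M$.
\end{itemize}
A frame has length $O(M)$. Below, $x(\Phi_C)$ is the sum of $x$ over its vertices
other than midpoints.

\begin{lemma}\label{lem:belt}
The following \DEF{belt inequality} is valid:
\[
\sum_{v\in A}c_vx_v+\sum_C\lambda_C\,x(\Phi_C)\geqslant\sum_C\lambda_C .
\]
\end{lemma}

\begin{proof}
Let $S$ be a hitting set, so that $H-S$ is planar. Call a belt \emph{intact} if $S$
misses its frame. For an intact belt $C$, let $S_C$ be the set of vertices of
$S\cap C^4$ that lie in $C'^4$ for no earlier intact belt $C'$. The sets $S_C$ are
disjoint, so it suffices to prove that $c(S_C)\geqslant\lambda_C$. Suppose that
$c(S_C)<\lambda_C$, and let $\z$ be the poles of $C$.

\begin{claim}
Let $[i,j]$ be a maximal interval disjoint from $I_C$. The frame rungs at $iM+M/4$
and $jM-M/4$ are connected in $H[C^4]-S$.
\end{claim}

\begin{proof}
The price of $[i,j]$ is at least $\lambda_C$, so some $[i,j]$-crossing $P$ in $H_C$
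avoids $S_C$. By Lemma~\ref{lem:rung}, $P$ meets both rungs. We reroute $P$ around its
vertices in $S$.

For an earlier intact belt $C'$, delete from $H_{C'}$ the poles and the guard rungs of
$C'$. Let $B(C')$ be the union of the remaining components that meet $C'^4$. By
Lemma~\ref{lem:rung}, $B(C')\subseteq C'^2$. For $u\in P$, let $C_u$ be the last such
belt with $u\in B(C_u)$, if there is one. There is one whenever $u\in S$.

Since $u\in C^1\cap C_u^2$ and $C_u$ precedes $C$, the belt $C$ is not local for $C_u$.
So $C_u$ is local for $C$. Let $G_u$ consist of the guard rungs of $C_u$ and its poles
outside $\z$. This set is connected, avoids $S\cup\z$, and lies within $d_\z$-distance
$6$ of $u$. If $C_u$ does not exist, let $G_u=\{u\}$. In either case
$G_u\subseteq C^4-S$.

We use the following observation. Suppose that $C_u$ is local for a belt, and that a
rung of that belt contains $u$ and avoids $\z$. Then this rung meets $G_u$. Indeed, the
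rung is adjacent to a pole of its own belt that is neither a pole of $C_u$ nor in
$C_u^1$. The rung has length at most $2$ and meets $C_u^2$, so it must contain a pole of
$C_u$. In particular, each of the two rungs in the claim meets some $G_u$.

It remains to show that $G_u\cup G_w$ is connected for consecutive vertices $u,w$ of
$P$. This is clear if neither $C_u$ nor $C_w$ exists, or if $C_u=C_w$. So assume that
$C_u$ exists, and that $C_w$ is earlier or does not exist. Then $w\notin B(C_u)$, and
therefore $w\in G_u$. If $C_w$ does not exist, we are done. Otherwise $w\in C_w^2$, so
the two belts have different pairs of poles, and their order shows that $C_u$ is not
local for $C_w$. Hence $C_w$ is local for $C_u$. It follows that $w$ is not a pole of
$C_u$, so $w$ lies on a guard rung of $C_u$. By the observation, that rung meets $G_w$.
\end{proof}

By the claim, consecutive portions of the equator in $\Phi_C$ either intersect or are
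connected in $H[C^4]-S$. So $C-S$ contains a walk from position $2M$ to position $0$
that goes the long way around. Together with the equator between positions $0$ and
$2M$, it joins the frame rungs at $M/2$, $M$ and $3M/2$ into a triangle minor. Both
poles are adjacent to these three rungs, and the poles are joined through the frame
rung outside $C$. This is a $K_5$ minor in $H-S$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:host}
A pair $(A,\{a\})$ with a host can be solved with ratio $O(1)$ in polynomial time.
\end{proposition}

\begin{proof}
Run the planarity tests of Section~\ref{sec:eq}, compute $D_1$ and $D_2$, and reject $x$
if it violates the belt inequality. Otherwise return $(D_1\cup D_2)\cap A$. This is a
solution by Lemma~\ref{lem:planar}, since neither set contains $a$ or a midpoint. As
$x(\Phi_C)\leqslant1/2$, the belt inequality gives
$\sum_C\lambda_C\leqslant2\sum_{v\in A}c_vx_v$. The bound on the cost now follows
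from~\eqref{eq:D1} and~\eqref{eq:D2}.
\end{proof}

%======================================================================
\section{A constant-factor approximation algorithm}\label{sec:alg}

\subsection{The algorithm}

Algorithm~\ref{alg:round} collects the steps of the rounding procedure.

\begin{algorithm}[H]
\caption{\label{alg:round}Rounding or rejecting a point $x\in[0,1]^{V(G)}$.}
\begin{itemize}
\item Put every vertex with $Lx_v>1$ into the solution and delete it from $G$.
\item Solve $(V(G),\varnothing)$ by Lemma~\ref{lem:back}. For each set of diameter at
most $\Delta$ that it submits:
\begin{itemize}
\item split the set by Lemma~\ref{lem:split};
\item solve each pair $(A_i,\{a_i\})$ by Lemma~\ref{lem:back}, answering the calls
with Proposition~\ref{prop:host}.
\end{itemize}
\item If a violated covering, sparsity or belt inequality is found at any point, stop
and return it.
\end{itemize}
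\end{algorithm}

\subsection{Analysis of the algorithm}

\begin{lemma}\label{lem:round}
Algorithm~\ref{alg:round} runs in expected polynomial time. It returns either a hitting
set of cost $O(\sum_vc_vx_v)$, or a valid inequality violated by $x$ whose encoding
length is polynomial in that of $(G,c)$.
\end{lemma}

\begin{proof}
The first step costs at most $L\sum_vc_vx_v$. By Proposition~\ref{prop:host} and
Lemma~\ref{lem:back}, each pair $(A_i,\{a_i\})$ is solved with ratio $O(1)$. The sets
$A_i$ are disjoint, so by Lemma~\ref{lem:split} every set of diameter at most $\Delta$
is solved with ratio $O(1)$. A second application of Lemma~\ref{lem:back} gives a
solution of cost $O(\vol(V(G)))=O(\sum_vc_vx_v)$.

Each step takes expected polynomial time. Levels and residual lengths are obtained by
additions and subtractions, so they keep a common denominator. The coefficients of our
inequalities are integers bounded by a polynomial in $|V(G)|$ times $1+c(V(G))$.
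\end{proof}

\begin{theorem}\label{thm:main}
There are an absolute constant $\alpha$ and a randomized algorithm, running in expected
polynomial time, that finds in every vertex-weighted graph $G$ a set $X$ such that $G-X$
is planar and $c(X)\leqslant\alpha\cdot OPT$. The same holds for the deletion of edges
from an edge-weighted graph.
\end{theorem}

\begin{proof}
For $B=0,1,2,4,\dots$, let $\mathcal P_B$ be the convex hull of the incidence vectors of
hitting sets, intersected with the half-space $\sum_vc_vx_v\leqslant B$. Run the
ellipsoid method to test whether $\mathcal P_B$ is empty; it needs polynomially many
calls to a separation oracle~\cite[Chapter~6]{GLS}. A query outside the unit cube or the
half-space is separated directly. Every other query is passed to
Algorithm~\ref{alg:round}. We stop as soon as that algorithm returns a hitting set, which
then has cost $O(B)$.

If this does not happen for some $B$, every query has been separated by a valid
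inequality. Then $\mathcal P_B$ is empty, and $B<OPT$. So we stop at a value
$B\leqslant2\cdot OPT$.

For the edge version, subdivide every edge, and give the new vertex the cost of the edge.
Give each original vertex a cost larger than $\alpha$ times the total cost of the edges.
The algorithm then deletes only new vertices, and these correspond to edges.
\end{proof}

%======================================================================
\end{document}
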